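\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Msym}{\mathbb{M}^{d\times d}_{\mathrm{sym}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

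\title{Weak solutions of the unsteady $p(\cdot,\cdot)$--Navier--Stokes equations\\
for all continuous exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the unsteady $p(\cdot,\cdot)$--Navier--Stokes equations in a bounded domain of
dimension two or three have a weak solution in the natural energy class for arbitrary data and
every continuous exponent with $1<p^-\le p^+<\infty$. In particular, in three dimensions the
exponent may touch or cross the value $\frac65$, at which the energy ceases to give compactness
of the convective term. The solutions satisfy the energy inequality up to an error $\eta t$,
where $\eta>0$ can be prescribed. The proof adds to the unknown a small field of travelling Hill
vortices, which depends continuously on the unknown. This feedback fits into the theory of
operators with the Bochner condition (M), and it produces an additional a priori estimate that
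excludes concentration of kinetic energy. The stress is identified by a pointwise compensated
compactness principle.

\medskip
\noindent\textbf{Keywords} Variable exponent spaces $\cdot$ Electrorheological fluids $\cdot$
Bochner condition (M) $\cdot$ Convex integration $\cdot$ Hill's vortex $\cdot$ Existence of weak
solutions

\noindent\textbf{Mathematics Subject Classification} 35Q35, 76A05, 35D30, 47H05
\end{abstract}

\section{Introduction}

Fix a bounded domain $\Omega\subseteq\R^d$, $d\in\{2,3\}$, and a finite time interval $I:=(0,T)$,
and put $Q_T:=I\times\Omega$ and $\Gamma_T:=I\times\partial\Omega$. We study the unsteady
$p(\cdot,\cdot)$--Navier--Stokes equations
\begin{equation}\label{eq:model}
\begin{alignedat}{2}
\partial_tu+\dv(u\otimes u)-\dv S(\cdot,\cdot,Du)+\nabla\pi&=f-\dv F&&\quad\text{in }Q_T,\\
\dv u&=0&&\quad\text{in }Q_T,\\
u&=0&&\quad\text{on }\Gamma_T,\\
u(0)&=u_0&&\quad\text{in }\Omega.
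\end{alignedat}
\end{equation}
The unknowns are the velocity $u$ and the pressure $\pi$, and $Du:=\frac12(\nabla u+\nabla u^\top)$
takes values in the space $\Msym$ of symmetric matrices. The exponent $p$ is a measurable function
on $Q_T$ with
\[
1<p^-:=\essinf_{Q_T}p\le p^+:=\esssup_{Q_T}p<\infty .
\]
On the extra stress $S:Q_T\times\Msym\to\Msym$ we impose, for a.e.\ $(t,x)\in Q_T$ and all
$A,B\in\Msym$:
\begin{description}
\item[(S.1)] $S$ is measurable in $(t,x)$ and continuous in the last variable.
\item[(S.2)] $|S(t,x,A)|\le\alpha|A|^{p(t,x)-1}+\beta_0(t,x)$
\quad($\alpha\ge1$, $\beta_0\in L^{p'(\cdot,\cdot)}(Q_T)$).
\item[(S.3)] $S(t,x,A):A\ge\alpha^{-1}|A|^{p(t,x)}-\beta_1(t,x)$ \quad($\beta_1\in L^1(Q_T)$).
\item[(S.4)] $(S(t,x,A)-S(t,x,B)):(A-B)\ge0$.
\end{description}
The standard example is $S(t,x,A)=\mu(\delta+|A|)^{p(t,x)-2}A$ with $\mu>0$ and $\delta\ge0$. It
describes electrorheological fluids, for which $p$ is a function of the electric field \cite{Ru00}.
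In \cite{K20}, Kaltenbach developed a pseudo-monotone operator theory for a version of
\eqref{eq:model} without the incompressibility constraint, and he named the weak solvability of
\eqref{eq:model} itself as the goal of that programme.

For a constant exponent, Diening, R\r{u}\v{z}i\v{c}ka and Wolf \cite{DRW10} obtained weak solutions
if $p>\frac{2d}{d+2}$. For variable exponents the known lower bounds are larger. After the work of
R\r{u}\v{z}i\v{c}ka \cite{Ru00}, Zhikov and Pastukhova \cite{Pas11,ZP12} treated
$p^->\frac{3d}{d+2}$ under an upper bound for $p^+$ in terms of $p^-$. Kaltenbach \cite{K23} removed
the upper bound for $\log$--H\"older continuous exponents. Bul\'{\i}\v{c}ek, Gwiazda, Skrzeczkowski and
Wo\'znicki \cite{BGSW23} admit exponents that are only measurable in time, provided that
$p^-\ge\frac{3d+2}{d+2}$. An overview is given in \cite[Sec.~1]{BK24}, where it is also pointed out
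that the parabolic Lipschitz truncation used in \cite{DRW10} is not available for variable exponents.

All these results rest on compactness, and for $d=3$ the energy estimate provides it only where
$p>\frac65$. Elsewhere the kinetic energy of approximate solutions may concentrate, which leaves a
defect measure in the limit equation (cf.~\cite{AF20}). In that range there is a different tool, the
convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS09}. With it, Burczak, Modena and
Sz\'ekelyhidi \cite{BMS21} constructed distributional solutions on the three-dimensional torus for all
initial data and constant $p<\frac{11}5$. Their gradients are controlled in $L^r$ with $r<\frac65$, so
that finite dissipation is obtained only for $p<\frac65$, and they satisfy no energy inequality.

An exponent with values on both sides of $\frac65$ is covered by neither method, and we know of no
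earlier existence result for it. The two methods cannot simply be applied one after the other. A
modification of the flow in one region changes the pressure everywhere, and no stability estimate is
known for weak solutions in the remaining region. The purpose of this paper is to overcome this
difficulty and to remove the lower bound on the exponent altogether.

\begin{thm}\label{thm:intro}
Let $d\in\{2,3\}$, let $p$ be continuous in $Q_T$ with $1<p^-\le p^+<\infty$, and assume
(S.1)--(S.4). Then, for all $u_0\in H$, $f\in L^2(Q_T)^d$, $F\in L^{p'(\cdot,\cdot)}(Q_T,\Msym)$ and
$\eta>0$, the system \eqref{eq:model} has a weak solution $u\in C_w(\overline I,H)$ with
$Du\in L^{p(\cdot,\cdot)}(Q_T,\Msym)$, such that for every $t\in\overline I$
\begin{equation}\label{eq:energy}
\frac12\|u(t)\|_2^2+\int_0^t(S(Du),Du)\,dt'
\le\frac12\|u_0\|_2^2+\int_0^t(f,u)+(F,Du)\,dt'+\eta t.
\end{equation}
\end{thm}

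The notation is explained in Section~\ref{sec:2}. Theorem~\ref{thm:intro} is contained in
Theorem~\ref{thm:main}, which also admits many discontinuous exponents. We do not obtain
\eqref{eq:energy} with $\eta=0$.

Let us describe the method. We look for $u$ in the form $u=z+v[z]$. The field $v[z]$ is small, it is
supported where $p$ is at most slightly larger than $\frac65$, and it depends continuously, but
non-locally in time, on the new unknown $z$. Testing the equation with $z$ gives the usual energy
terms and the additional term
\[
\int_0^t(\partial_tv,z)-(u\otimes u,Dz)\,dt' .
\]
We design $v[z]$ in such a way that this term is coercive and controls $z$ locally in
$L^1_tL^\infty_x$, which excludes concentration. The field $v[z]$ is a sum of Hill vortices on a sequence
of scales. The vortices of one level are sent through the places where $z$ is compressed most strongly,
and there they extract energy from $z$. The errors they cause are dominated by the energy extracted on
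the next level. In contrast to the usual convex integration schemes, no Reynolds stress is cancelled, and
only one scalar inequality is needed. The viscous stress takes no part in the construction of $v[z]$ and
is handled by monotonicity alone. For this reason neither $S$ nor $F$ has to be regular.

Several ingredients have predecessors. Bru\`e, Colombo and Kumar \cite{BCK24} discovered, for the planar
Euler equations, that a single travelling vortex of variable size, combined with averaging in time,
carries convex integration slightly beyond the critical Sobolev exponent. Nguyen and Wang \cite{NW26}
transferred this to the three-dimensional Navier--Stokes equations by means of Hill's vortex. Our building
blocks follow these papers. A convex integration scheme coupled to a second equation, which is linear
there, is used by Hofmanov\'a, Zhu and Zhu \cite{HZZ23}. Continuous selection by time sharing goes back
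to Antosiewicz and Cellina \cite{AC75}. The sources of the compensated compactness argument are named in
Section~\ref{sec:3}.

\medskip
\textbf{Plan of the paper:} Section~\ref{sec:2} fixes the notation and lists the known results that we
use. Section~\ref{sec:3} contains the compensated compactness principle. Section~\ref{sec:4} treats a
single travelling vortex, and Section~\ref{sec:5} assembles these vortices into the feedback $v[z]$. The
approximate problem is solved in Section~\ref{sec:6}, and its solutions are estimated in
Section~\ref{sec:7}. The main theorem is proved in Section~\ref{sec:8} and applied to electrorheological
fluids in Section~\ref{sec:9}.

\section{Preliminaries}\label{sec:2}

\subsection{Basic notation}

Functions on $\Omega$ are extended by zero to $\R^d$. The symbols $\|\cdot\|_q$ and $(\cdot,\cdot)$
stand for the $L^q$--norm and the $L^2$--pairing in the space variable, and $*$ is convolution in space.
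We write $Q_t:=(0,t)\times\Omega$ and $S(A):=S(\cdot,\cdot,A)$. The closed ball with centre $x$ and radius
$a$ is $B_a(x)$, and $B_a:=B_a(0)$. We fix a smooth radial function $\omega\ge0$ with support in $B_1$ and
integral one, and set $\omega_a:=a^{-d}\omega(\cdot/a)$.

Let $\mathcal V$ be the space of solenoidal fields in $C_0^\infty(\Omega)^d$. Its closures in
$L^2(\Omega)^d$ and in $W^{1,q}_0(\Omega)^d$, $1<q<\infty$, are $H$ and $V_q$. By Korn's inequality,
$\|D\cdot\|_q$ is an equivalent norm on $V_q$. The weakly continuous functions with values in $H$ form the
space $C_w(\overline I,H)$.

\subsection{Evolution equations}

Let $s\in[2,\infty)$, $\mathcal X:=L^s(I,V_s)$ and $\mathcal Y:=L^\infty(I,H)$. We use the following
notions from \cite{K22}, see also \cite[Sec.~2.2]{K20}. They do not require the operator to be local in time.

\begin{defn}
An operator $\mathcal A:\mathcal X\cap\mathcal Y\to\mathcal X^*$
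\begin{description}
\item[(i)] satisfies the \textbf{Bochner condition (M)} if $\mathcal Az=z^*$ holds whenever
$z_i\weakto z$ in $\mathcal X$, $z_i\overset{*}{\weakto}z$ in $\mathcal Y$, $z_i(t)\weakto z(t)$ in $H$ for
a.e.\ $t\in I$, $\mathcal Az_i\weakto z^*$ in $\mathcal X^*$ and
$\limsup_i\langle\mathcal Az_i,z_i\rangle\le\langle z^*,z\rangle$;
\item[(ii)] is \textbf{Bochner coercive} with respect to $u_0\in H$ if the set of all $z$ with
$\frac12\|z(t)\|_2^2+\langle\mathcal Az,z\mathbf 1_{[0,t]}\rangle\le\frac12\|u_0\|_2^2$ for a.e.\ $t\in I$
is bounded in $\mathcal X\cap\mathcal Y$.
\end{description}
\end{defn}

\begin{thm}\label{thm:abstract}
Let $\mathcal A:\mathcal X\cap\mathcal Y\to\mathcal X^*$ be bounded and have the properties (i) and (ii).
Then, there is $z\in\mathcal X\cap C^0(\overline I,H)$ with $\frac{dz}{dt}+\mathcal Az=0$ in $\mathcal X^*$
and $z(0)=u_0$. It satisfies
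$\frac12\|z(t)\|_2^2+\langle\mathcal Az,z\mathbf 1_{[0,t]}\rangle=\frac12\|u_0\|_2^2$ for all $t\in\overline I$.
\end{thm}

\begin{proof}
See \cite[Theorem 6.1]{K22}, as stated in \cite[Sec.~2.2]{K20}. The last identity is the formula of
integration by parts.
\end{proof}

\begin{prop}\label{prop:LM}
Let $1<q<\infty$ and let $(u_n)$ be bounded in $L^q(I,V_q)\cap L^\infty(I,H)$. If $u_n\weakto u$ in
$L^q(I,V_q)$ and $u_n(t)\weakto u(t)$ in $H$ for a.e.\ $t\in I$, then $u_n\to u$ in $L^q(Q_T)^d$.
\end{prop}

\begin{proof}
See \cite[Proposition 1]{LM87}.
\end{proof}

\subsection{Variable exponent spaces and weak solutions}

The space $L^{p(\cdot,\cdot)}(Q_T)$ consists of the measurable $g$ with $\int_{Q_T}|g|^p<\infty$, and
$p':=\frac p{p-1}$. We need only elementary facts about it (cf.~\cite[Chap.~3]{DHHR11}), namely H\"older's
inequality and the embedding $L^{p(\cdot,\cdot)}\hookrightarrow L^{q(\cdot,\cdot)}$ on sets where $q\le p$.
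By (S.1), (S.2) and Vitali's theorem, $A\mapsto S(A)$ is bounded and continuous from
$L^{p(\cdot,\cdot)}(Q_T,\Msym)$ to $L^{p'(\cdot,\cdot)}(Q_T,\Msym)$. From now on, $S$ satisfies
(S.1)--(S.4), and
\begin{equation}\label{eq:data}
u_0\in H,\qquad f\in L^2(Q_T)^d,\qquad F\in L^{p'(\cdot,\cdot)}(Q_T,\Msym).
\end{equation}

\begin{defn}\label{def:weak}
A function $u\in C_w(\overline I,H)\cap L^{p^-}(I,V_{p^-})$ with $Du\in L^{p(\cdot,\cdot)}(Q_T,\Msym)$ is a
\textbf{weak solution} of \eqref{eq:model} if for all $\varphi\in\mathcal V$ and $t\in\overline I$
\begin{equation}\label{eq:weak}
(u(t),\varphi)+\int_0^t(S(Du)-u\otimes u-F,D\varphi)\,dt'=(u_0,\varphi)+\int_0^t(f,\varphi)\,dt'.
\end{equation}
\end{defn}

\subsection{Young measures and Fourier multipliers}\label{sec:2.4}

Let $Q$ be a bounded open set. A bounded sequence $(Z_n)$ in $L^1(Q,\R^N)$ has a subsequence which
generates a Young measure $(\nu_y)_{y\in Q}$ (cf.~\cite[Sec.~3]{Mu99}). For a Carath\'eodory function $h$,
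the sequence $h(\cdot,Z_n)$ then converges weakly in $L^1(Q)$ to $y\mapsto\langle\nu_y,h(y,\cdot)\rangle$,
provided that it is equi-integrable. If $h$ is only bounded from below by an integrable function of $y$, then
\begin{equation}\label{eq:lsc}
\int_Q\langle\nu_y,h(y,\cdot)\rangle\,dy\le\liminf_{n\to\infty}\int_Qh(y,Z_n(y))\,dy .
\end{equation}
Adding a sequence that tends to zero in measure does not change the Young measure.

On the torus $\T:=(\R/2\pi\mathbb Z)^{1+d}$ we denote the frequencies by
$(\tau,\xi)\in\mathbb Z\times\mathbb Z^d$ and set $\theta:=\tau/|\xi|^2\in\R\cup\{\infty\}$, with
$\theta:=0$ at the origin. Let $m$ be smooth on $\R\cup\{\infty\}$, i.e., $m(x)$ and $m(1/x)$ are smooth
on $\R$. By the Marcinkiewicz multiplier theorem and transference (cf.~\cite[Secs.~6.2 and 4.3]{Gr14}), the
symbol $m(\theta)$ defines a bounded operator on $L^q(\T)$ for every $1<q<\infty$. The norms of
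$m(\eps\theta)$ and $m(-\eps/\theta)$ are bounded uniformly in $\eps>0$, because the Marcinkiewicz condition
is invariant under dilations of $\tau$.

We call a family of functions $g$ \textbf{$q$--equi-integrable} if the functions $|g|^q$ are
equi-integrable. Equivalently, the functions $g$ can be split into a uniformly bounded part and a part
that is uniformly as small as we wish in $L^q$. This splitting gives two facts.
\begin{description}
\item[(E.1)] If a family of operators is uniformly bounded on $L^q(\T)$ and on $L^{2q}(\T)$, then the
images of a $q$--equi-integrable family under all these operators form a $q$--equi-integrable family.
\item[(E.2)] Within a $q$--equi-integrable family, $\|g\|_{L^1}\to0$ implies $\|g\|_{L^q}\to0$.
\end{description}

\section{A pointwise compensated compactness principle}\label{sec:3}

This section provides a substitute for the parabolic Lipschitz truncation. Parabolic compensated
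compactness was brought to variable exponent problems by Zhikov and Pastukhova \cite{ZP10,Pas11}. Our version
is formulated for Young measures, so that the exponent can be frozen at a point. We localize and truncate as
Fonseca and M\"uller do in \cite{FM99}. The use of equi-integrability to make up for constraints that hold only
in a weak norm is familiar from \cite{CDM11}, and from \cite{SX25} for parabolic problems with a constant exponent.

\begin{prop}\label{prop:cc}
Let $Q\subseteq\R^{1+d}$ be bounded and open and $\sigma>1$. Let $A_n,B_n:Q\to\Msym$ and $\pi_n:Q\to\R$
converge weakly to zero in $L^\sigma(Q)$ and satisfy, in the sense of distributions,
\begin{equation}\label{eq:constraints}
\Delta A_n=2D\dv A_n,\qquad\partial_tA_n=D\dv(B_n-\pi_n\Id).
\end{equation}
Assume that $(A_n,B_n)$ generates the Young measure $(\nu_y)_{y\in Q}$, and that for a.e.\ $y\in Q$ there is
$q=q(y)\in(1,\infty)$ with $\langle\nu_y,|A|^q+|B|^{q'}\rangle<\infty$. Then,
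$\langle\nu_y,A:B\rangle=0$ for a.e.\ $y\in Q$.
\end{prop}

The core of the proof is the homogeneous case.

\begin{lem}\label{lem:cc}
Proposition~\ref{prop:cc} holds if $Q=(-1,1)^{1+d}$ and $\nu_y=\nu$ does not depend on $y$.
\end{lem}

\begin{proof}
We regard $Q$ as a subset of $\T$ and fix $0\ne\varphi\in C_0^\infty(Q)$ and
$1<\sigma_0<\min\{\sigma,q,q'\}$. We write $g_n\approx\tilde g_n$ if $g_n-\tilde g_n\to0$ in
$L^{\sigma_0}(\T)$, and $(\cdot,\cdot)_\T$ for the pairing on $\T$.

\textbf{Step 1: Truncation.} Let $h:=|A|^q+|B|^{q'}$ and $h_n:=|A_n|^q+|B_n|^{q'}$. For fixed $L$ we have
$\int_Q\min\{h_n,L\}\to|Q|\langle\nu,\min\{h,L\}\rangle$. Hence, we can choose $L_n\to\infty$ with
$\int_Q\min\{h_n,L_n\}\to|Q|\langle\nu,h\rangle$. By subtraction,
$\int_Q(\min\{h_n,L_n\}-L)_+\to|Q|\langle\nu,(h-L)_+\rangle$, so that $\min\{h_n,L_n\}$ is equi-integrable. Set
\[
(a_n,b_n):=\varphi\,\mathbf 1_{\{h_n\le L_n\}}(A_n,B_n).
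\]
Then, $(a_n)$ is $q$--equi-integrable and $(b_n)$ is $q'$--equi-integrable. Since $|\{h_n>L_n\}|\to0$, we have
$a_n\approx\varphi A_n$, $b_n\approx\varphi B_n$ and
$(a_n,b_n)_\T\to\langle\nu,A:B\rangle\int_Q\varphi^2$. We have to show that this limit vanishes.

\textbf{Step 2: The constraints.} Let $P_0$ be the multiplier with the symbol
$M\mapsto\hat\xi\otimes M\hat\xi+M\hat\xi\otimes\hat\xi$ on $\Msym$, where $\hat\xi:=\xi/|\xi|$, and
$\hat\xi:=0$ if $\xi=0$. It is composed of Riesz transforms, and $2D\dv=\Delta P_0$. The symbol is
self-adjoint with eigenvalues in $\{0,1,2\}$. Thus, $P:=1-(1-P_0)^2$ is the orthogonal projection belonging to
the eigenvalue $1$. We have $PP_0=P$. Moreover, $P$ annihilates multiples of $\Id$, because
$\Id-\hat\xi\otimes\hat\xi$ and $\hat\xi\otimes\hat\xi$ belong to the eigenvalues $0$ and $2$.

The functions $\varphi A_n$, $\varphi B_n$, $\varphi\pi_n$ satisfy \eqref{eq:constraints} on $\T$ up to terms
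$g_n^0+\sum_j\partial_{x_j}g_n^j$, where $g_n^j\weakto0$ in $L^\sigma(\T)$, and their mean values tend to zero.
On functions with mean value zero, $(\partial_t-\Delta)^{-1}$ and $\partial_{x_j}(\partial_t-\Delta)^{-1}$ are
convolutions with integrable kernels, hence compact on $L^\sigma(\T)$. The symbol of
$-\Delta(\partial_t-\Delta)^{-1}$ is $\Lambda:=(1+i\theta)^{-1}$. Therefore,
\begin{equation}\label{eq:cc1}
\Lambda(1-P_0)a_n\approx0,\qquad 2(1-\Lambda)a_n+\Lambda P_0(b_n-\varphi\pi_n\Id)\approx0 .
\end{equation}
Let $\chi\in C_0^\infty(\R)$ be real, even and equal to one near zero, and $\chi_\eps:=\chi(\eps\theta)$. We apply
$(1-\chi_\eps)(1+i\theta)/(i\theta)$ to the second relation. Since
$(1-\chi_\eps)/(i\theta)=\eps\,m(\eps\theta)$ with $m(x):=(1-\chi(x))/(ix)$, this gives
\begin{equation}\label{eq:cc2}
\limsup_{n\to\infty}\|(1-\chi_\eps)a_n\|_{L^{\sigma_0}(\T)}\le C\eps .
\end{equation}
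Applying $\chi_\eps(1+i\theta)(1-P_0)$ to the first relation, we get $\chi_\eps(1-P)a_n\approx0$. As $\eps$ is
arbitrary, $a_n\approx Pa_n$. By (E.1) and (E.2), even $a_n-Pa_n\to0$ in $L^q(\T)$. Hence, the
$q'$--equi-integrable sequence $c_n:=\frac12Pb_n$ satisfies $(a_n,b_n)_\T-2(a_n,c_n)_\T\to0$. Applying $P$ to
the second relation in \eqref{eq:cc1}, we also find
\begin{equation}\label{eq:cc3}
(1-\Lambda)a_n+\Lambda c_n\approx0 .
\end{equation}

\textbf{Step 3: Conclusion.} We deduce $(a_n,c_n)_\T\to0$ from \eqref{eq:cc3} and the equi-integrability alone.
Replacing $\theta$ by $-1/\theta$ interchanges $\Lambda$ and $1-\Lambda$, and thus the roles of $a_n$ and $c_n$.
So we may assume $q\ge2$. As above, \eqref{eq:cc3} implies \eqref{eq:cc2}. We split
\[
(a_n,c_n)_\T=((1-\chi_\eps)a_n,c_n)_\T+(a_n,\chi_\eps c_n+i\theta\chi_\eps a_n)_\T
-(a_n,i\theta\chi_\eps a_n)_\T .
\]
The last term is zero, since $a_n\in L^2(\T)$ is real and $i\theta\chi_\eps$ is a real skew-adjoint operator.
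The sequence $\chi_\eps c_n+i\theta\chi_\eps a_n$ is $q'$--equi-integrable by (E.1) and $q'\le q$. It is the image
of the left-hand side of \eqref{eq:cc3} under $\chi_\eps(1+i\theta)$. By (E.2), the second term therefore tends to
zero for fixed $\eps$. Finally, $\{(1-\chi_\eps)a_n\}_{\eps,n}$ is $q$--equi-integrable by (E.1). So
\eqref{eq:cc2} and (E.2) show that the first term tends to zero if first $n\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop:cc})]
Let $1<\sigma_1<\sigma$. For a subsequence, $Z_n:=(A_n,B_n,\pi_n)$ generates a Young measure $(\tilde\nu_y)$ with
barycentre zero and marginal $(\nu_y)$. Let $\mathcal G$ consist of $|\cdot|^{\sigma_1}$ and a countable dense set
of continuous functions vanishing at infinity. Almost every $y_0=(t_0,x_0)$ is a Lebesgue point, with respect to
parabolic cubes, of all the functions $y\mapsto\langle\tilde\nu_y,h\rangle$, $h\in\mathcal G$. For such $y_0$ consider
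\[
Z_{n,r}(t,x):=Z_n(t_0+r^2t,x_0+rx),\qquad(t,x)\in Q_0:=(-1,1)^{1+d}.
\]
These functions satisfy \eqref{eq:constraints}. For $h\in\mathcal G$ and $\varphi\in C^0(\overline{Q_0})$ we have
\[
\lim_{r\to0}\lim_{n\to\infty}\int_{Q_0}\varphi\,h(Z_{n,r})=\langle\tilde\nu_{y_0},h\rangle\int_{Q_0}\varphi .
\]
Hence, a diagonal sequence is bounded in $L^{\sigma_1}(Q_0)$ and generates the homogeneous measure
$\tilde\nu_{y_0}$. In particular, it converges weakly to zero, and Lemma~\ref{lem:cc} applies.
\end{proof}

\section{Travelling Hill vortices}\label{sec:4}

In this section and the next one, $d=3$. All errors will have to be estimated by the supremum of the symmetric
gradient, for which Korn's inequality fails. The following lemma replaces it.

\begin{lem}\label{lem:radial}
Let $\psi$ be a rotation invariant signed measure supported in $B_a$ with $\psi(B_a)=0$ and total variation
$\|\psi\|$. Then, every smooth solenoidal field $\varphi$ satisfies
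\[
|(\psi*\varphi)(x)|\le2a\|\psi\|\,\|D\varphi\|_{L^\infty(B_a(x))} .
\]
\end{lem}

\begin{proof}
Let $x=0$. The field $g(y):=\psi(B_{|y|})\,y/(4\pi|y|^3)$ is supported in $B_a$ and satisfies $\dv g=\psi$ and
$\|g\|_1\le a\|\psi\|$. It is the gradient of a radial function with compact support. Thus, for a unit vector
$\xi$ we have $(g,\partial_\xi\varphi)=0$, and
$\xi\cdot\int\varphi\,d\psi=-(g,\nabla(\xi\cdot\varphi))=-2(\xi\otimes g,D\varphi)$.
\end{proof}

Let $\mathbb P:=1-\nabla\Delta^{-1}\dv$ be the Helmholtz projection on $\R^3$. We set
$\varrho(x):=\frac{15}{8\pi}(1-|x|^2)_+$, which has integral one, and $\varrho_a:=a^{-3}\varrho(\cdot/a)$. For a
unit vector $\xi$ we define
\[
\Phi_a:=\mathbb P(\varrho_a\xi)=a^{-3}\Phi_1(\cdot/a),\qquad
\Psi_a:=\mathbb P(\omega_a\xi)=a^{-3}\Psi_1(\cdot/a).
\]
By Newton's theorem, both fields coincide outside of $B_a$ with the dipole
$\nabla\partial_\xi(4\pi|x|)^{-1}$, which does not depend on $a$. The field $\Psi_1$ is smooth. The field $\Phi_1$
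is Hill's spherical vortex \cite{Hi94}, a travelling wave of the Euler equations. We verify this in the form in
which it will be used.

\begin{lem}\label{lem:hill}
The field $\Phi_1$ is Lipschitz continuous, and every solenoidal $\varphi\in C_0^\infty(\R^3)^3$ satisfies
\[
(\Phi_a\otimes\Phi_a,D\varphi)=\frac1{2\pi a^3}(\varrho_a\,\xi\otimes\xi,D\varphi).
\]
\end{lem}

\begin{proof}
By scaling, let $a=1$. In $B_1$ we have
$\nabla\Delta^{-1}\varrho=\frac{15}{8\pi}(\frac13-\frac15|x|^2)x$. This gives
\[
V:=\Phi_1-\frac{\xi}{2\pi}=\frac3{4\pi}\big((1-2|x|^2)\xi+(x\cdot\xi)x\big)\quad\text{in }B_1 .
\]
On the unit sphere, $\Phi_1=\frac1{4\pi}(3(x\cdot\xi)x-\xi)$ agrees with the dipole, so $\Phi_1$ is Lipschitz
continuous. As $V-\varrho\xi$ is a gradient, a.e.\ in $\R^3$ we have
\[
(V\cdot\nabla)V-\tfrac12\nabla|V|^2=(V\cdot\nabla\varrho)\xi-(V\cdot\xi)\nabla\varrho
=\frac{45}{32\pi^2}\nabla\Big[(1-|x|^2)_+\big(|x|^2-(x\cdot\xi)^2\big)\Big].
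\]
Hence, $(\Phi_1\cdot\nabla)\Phi_1-\frac1{2\pi}\partial_\xi\Phi_1=(V\cdot\nabla)V$ is a gradient. Testing with
$\varphi$ yields
$(\Phi_1\otimes\Phi_1,D\varphi)=\frac1{2\pi}(\Phi_1,\partial_\xi\varphi)
=\frac1{2\pi}(\varrho\xi,\partial_\xi\varphi)$.
\end{proof}

Next, we fix all parameters. No attempt is made to optimize them. Let $p_1:=\frac65+10^{-6}$, and for $k\ge1$
\begin{equation}\label{eq:param}
\begin{gathered}
\lambda_k:=2^{400^k},\qquad e_k:=\lambda_k^{-1/400},\qquad
\ell_k:=\lambda_k^{-2},\qquad L_k:=\lambda_k^{-7},\qquad R_k:=\lambda_k^{-8},\\
\tau_k:=\lambda_k^{-57},\qquad N_k:=\lambda_k^{160},\qquad
c_k:=\frac{L_kN_k}{\tau_k}=\lambda_k^{210},\qquad
r_k:=\Big(\frac{e_k}{2\pi}\Big)^{1/3}\lambda_k^{-140}.
\end{gathered}
\end{equation}
We will constantly use that $\lambda_{k+1}=\lambda_k^{400}$, $e_{k+1}=\lambda_k^{-1}$ and
$2\pi c_k^2r_k^3=e_k$. A vortex of level $k$ has energy of order $e_k$, radius $r_k$ and speed $c_k$. It is cut off
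at distance $R_k$ and travels the distance $L_k$. It grows and shrinks according to the function
$b(\vartheta):=\min\{2\vartheta,2-2\vartheta\}$, for which $\int_0^1b^3\,d\vartheta=\frac14$.

\begin{defn}\label{def:pass}
The \textbf{pass} of level $k$ with starting time $t_0$, starting point $x_0$, direction $\xi\in\mathbb S^2$ and
amplitude $g\in[0,1]$ is the following field $w$. For $t=t_0+\vartheta\tau_k/N_k$ with $0<\vartheta<1$ we put
\begin{gather*}
X(t):=x_0+\vartheta L_k\xi,\qquad r(t):=g\,b(\vartheta)r_k,\qquad m(t):=2\pi c_kr(t)^3,\\
w(t):=m(t)\big(\Phi_{r(t)}-\Psi_{R_k}\big)(\cdot-X(t)).
\end{gather*}
For all other $t$, and if $g=0$, we put $w(t):=0$.
\end{defn}

The field $w(t)$ is solenoidal and Lipschitz continuous, and it is supported in $B(t):=B_{R_k}(X(t))$. Note that
$\dot X=c_k\xi$ and $mc_k=e_kg^3b(\vartheta)^3$.

\begin{lem}\label{lem:size}
A pass of level $k$ is Lipschitz continuous in time with values in $L^2(\R^3)^3$. With an absolute constant $C$,
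it satisfies for a.e.\ $t$
\begin{gather*}
\|w\|_1\le Ce_k^{1/4}r_k^{3/2},\qquad\|w\|_2\le Ce_k^{1/2},\qquad\|w\|_\infty\le C\lambda_k^{210},\\
\|\nabla w\|_{p_1}\le Ce_k^{1/4},\qquad
\|\nabla w\|_2\le Ce_k^{1/2}r_k^{-1}\le C\lambda_k^{140},\qquad
\|\partial_tw\|_2\le C\lambda_k^{350}.
\end{gather*}
\end{lem}

\begin{proof}
The fields $\Phi_1$, $\Psi_1$ are bounded by $C(1+|x|)^{-3}$ and their gradients by $C(1+|x|)^{-4}$. Since
$r\le r_k\le R_k$, scaling gives $\|w\|_\infty\le Cc_k$ and, for $1\le q\le2$,
\begin{equation}\label{eq:scaling}
\|w\|_1\le Cc_kr^3\Big(1+\log\frac{R_k}r\Big),\qquad\|w\|_2\le Cc_kr^{3/2},\qquad
\|\nabla w\|_q\le Cc_kr^{3/q-1}.
\end{equation}
The right-hand sides increase with $r$, and $c_kr_k^{3/2}\le e_k^{1/2}$. Moreover,
$r_k\ge\frac12e_k^{56001}$ and $\frac52-\frac3{p_1}<3\cdot10^{-6}$. Thus, both $1+\log(R_k/r_k)$ and
$r_k^{3/p_1-5/2}$ are at most $Ce_k^{-1/4}$. This proves the first five estimates. Next,
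\begin{equation}\label{eq:dtw}
\partial_tw=-c_k\partial_\xi w+\mathbb P(\psi\xi)(\cdot-X),\qquad
\psi:=2\pi c_k\,\partial_t\big[\varrho(\cdot/r)-r^3\omega_{R_k}\big].
\end{equation}
The function $\psi$ is radial, is supported in $B_{R_k}$ and has integral zero. Because of
$|\dot r|\le2r_kc_k/L_k\le c_k$,
\begin{equation}\label{eq:psi}
\|\psi\|_1\le Cc_kr^2|\dot r|\le Ce_k/L_k,\qquad\|\psi\|_2\le Cc_kr^{1/2}|\dot r|\le Cc_k^2r_k^{1/2}.
\end{equation}
Hence, $\|\partial_tw\|_2\le Cc_k^2r_k^{1/2}\le C\lambda_k^{350}$. By \eqref{eq:scaling}, $\|w(t)\|_2$ tends to zero
at both ends of the pass.
\end{proof}

The following proposition says that a pass acts on solenoidal fields like the stress
$mc_k\,\omega_{R_k}(\cdot-X)\,\xi\otimes\xi$, up to an error that is smaller by the factor $e_{k+1}$.

\begin{prop}\label{prop:pass}
Let $w$ be a pass of level $k$. For $\varphi\in W^{1,2}(\R^3)^3$ and a.e.\ $t$ with $w(t)\ne0$ set
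\[
\mathcal R(\varphi):=(\partial_tw,\varphi)-(w\otimes w,D\varphi)
+mc_k\,\xi\otimes\xi:(\omega_{R_k}*D\varphi)(X).
\]
Then, with $B=B(t)$ and an absolute constant $C$, it holds:
\begin{description}
\item[(i)] $|\mathcal R(\varphi)|\le C\lambda_k^{350}\|\varphi\|_{L^\infty(B)}$.
\item[(ii)] If $\varphi\in C_0^\infty(\R^3)^3$ is solenoidal, then
\[
|(\partial_tw,\varphi)|\le Ce_k\|D\varphi\|_\infty,\qquad
|\mathcal R(\varphi)|\le Ce_k\big(e_{k+1}\|D\varphi\|_{L^\infty(B)}+\|\varphi\|_2\big).
\]
\end{description}
\end{prop}

\begin{proof}
\textbf{ad (i)} Integrate by parts in the last two terms. The fields $\partial_tw$, $(w\cdot\nabla)w$ and
$\nabla\omega_{R_k}(\cdot-X)$ are supported in $B$, and their $L^1$--norms are at most $C\lambda_k^{350}$.

\textbf{ad (ii)} We may assume $X(t)=0$. Since $\mathbb P\varphi=\varphi$, formula \eqref{eq:dtw} gives
\[
(\partial_tw,\varphi)=mc_k\big((\varrho_r-\omega_{R_k})\,\xi\otimes\xi,D\varphi\big)+(\psi\xi,\varphi).
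\]
By Lemma~\ref{lem:radial}, \eqref{eq:psi} and $R_k/L_k=e_{k+1}$, the last term is at most
$Ce_ke_{k+1}\|D\varphi\|_{L^\infty(B)}$ in modulus. This proves the first estimate. By Lemma~\ref{lem:hill} and
$m=2\pi c_kr^3$,
\[
mc_k(\varrho_r\,\xi\otimes\xi,D\varphi)=(m\Phi_r\otimes m\Phi_r,D\varphi).
\]
Inserting $m\Phi_r=w+m\Psi_{R_k}$, we arrive at
\[
\mathcal R(\varphi)=(\psi\xi,\varphi)+2m(w\otimes\Psi_{R_k},D\varphi)
-m^2\big((\Psi_{R_k}\cdot\nabla)\Psi_{R_k},\varphi\big).
\]
It remains to use $m\le e_k\lambda_k^{-210}$, $\|w\|_2\le C$, $\|\Psi_{R_k}\|_2\le C\lambda_k^{12}$ and
$\|(\Psi_{R_k}\cdot\nabla)\Psi_{R_k}\|_2\le C\lambda_k^{44}$.
\end{proof}

\section{The feedback operator}\label{sec:5}

Let $U$ be the largest open subset of $Q_T$ on which $p\le p_1$ almost everywhere. It is exhausted by the compact sets
\[
K_k:=\{y\in U\mid\dist(y,\R^4\setminus U)\ge2^{-k}\},
\]
whose time slices we denote by $K_k(t)$. For $z\in L^2(I,H)$ we set
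\[
z_k:=\omega_{\ell_k}*z,\qquad G_k(t):=\max_{x\in K_k(t)}|Dz_k(t,x)|,
\]
with $G_k(t):=0$ if $K_k(t)=\emptyset$. For fixed $t$, the number $G_k(t)$ is a seminorm of $z(t)$, and
\begin{equation}\label{eq:Gcrude}
G_k(t)\le C\ell_k^{-5/2}\|z(t)\|_2=C\lambda_k^5\|z(t)\|_2 .
\end{equation}
The function $G_k$ is upper semi-continuous if $z\in C^0(\overline I,H)$. Hence, it is measurable in general, and
$z\mapsto G_k$ is continuous from $L^2(I,H)$ to $L^2(I)$. The task of the vortices of level $k$ is to extract energy
from $z$ at a rate comparable to $e_kG_k$.

A \textbf{slot} of level $k$ is an interval $J=[l\tau_k,(l+1)\tau_k]$, $l\in\mathbb Z$, for which
$K_J:=\bigcup_{t\in J}K_k(t)$ is not empty. The numbers $\ell_k$, $L_k$, $R_k$, $\tau_k$ and $\lambda_kr_k$ are all
at most $\ell_k\le2^{-k-6}$. In particular,
\begin{equation}\label{eq:geometry}
J\times(K_J+B_{2^{-k-2}})\subseteq K_{k+1},\qquad J\subseteq[2^{-k-1},T).
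\end{equation}
For each slot we fix, independently of $z$, points $(x_j,\xi_j)$, $j=1,\dots,M$, which are
$\lambda_k^{-28}$--dense in $(K_J+B_{\ell_k})\times\mathbb S^2$, with $M\le C(\Omega)\lambda_k^{140}$.

Given $z$, we measure the compression in the direction $\xi$, at a point and along a pass, by
\begin{align*}
\kappa(t,x,\xi)&:=-\xi\otimes\xi:D(\omega_{R_k}*z(t))(x),\\
\overline\kappa(t,x,\xi)&:=\int_0^1b(\vartheta)^3\,\kappa(t,x+\vartheta L_k\xi,\xi)\,d\vartheta .
\end{align*}
Both functions are bounded by $C\lambda_k^{20}\|z(t)\|_2$ and are Lipschitz continuous in $(x,\xi)$ with constant
$C\lambda_k^{28}\|z(t)\|_2$. On the slot $J$ we put
\[
\kappa_j:=\frac1{\tau_k}\int_J\overline\kappa(t,x_j,\xi_j)\,dt,\qquad\kappa^*:=\max_j\kappa_j .
\]
A maximizing index does not depend continuously on $z$. We therefore share the $N_k$ passes that fit into $J$
among the almost maximizing indices. Let $\mu_j:=(1+\kappa_j-\kappa^*)_+$, $\Theta_0:=0$ and
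\[
\Theta_j:=N_k\frac{\mu_1+\dots+\mu_j}{\mu_1+\dots+\mu_M},\qquad
\gamma_{ij}:=\min\big\{1,\dist\big(i,\R\setminus(\Theta_{j-1},\Theta_j)\big)\big\}
\]
for $i=0,\dots,N_k-1$ and $j=1,\dots,M$. The denominator is at least one. The following properties are immediate.
\begin{description}
\item[(W.1)] For each $i$ there is at most one $j$ with $\gamma_{ij}>0$, and then $\kappa_j>\kappa^*-1$.
\item[(W.2)] For all but at most $2(M+1)$ indices $i$ there is $j$ with $\gamma_{ij}=1$.
\item[(W.3)] $\gamma_{0j}=0$ for all $j$.
\end{description}
Finally, the vortices are switched off in those slots in which $z$ is too irregular on the next scale. This is done
by the factor
\begin{equation}\label{eq:switch}
\zeta_J:=\min\Big\{1,\Big(2-\lambda_k^7\int_JG_{k+1}\,dt\Big)_+\Big\}.
\end{equation}

\begin{defn}\label{def:feedback}
For $z\in L^2(I,H)$, the \textbf{feedback of level $k$} is the sum $w_k[z]$, over all slots $J$ of level $k$ and
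all $i,j$, of the passes with starting time $\min J+i\tau_k/N_k$, starting point $x_j$, direction $\xi_j$ and
amplitude $\zeta_J\gamma_{ij}$.
\end{defn}

\begin{prop}\label{prop:feedback}
The following statements hold true:
\begin{description}
\item[(i)] At each time at most one pass in $w_k[z]$ is non-zero, so that $w_k[z]$ obeys the bounds of
Lemma~\ref{lem:size}. Its support lies in $K_{k+1}\subseteq U$, and $w_k[z](t)=0$ for $t\le2^{-k-1}$.
\item[(ii)] If $z^i\to z$ in $L^2(I,H)$, then $w_k[z^i]\to w_k[z]$ in $L^2(I,V_2)$ and
$\partial_tw_k[z^i]\weakto\partial_tw_k[z]$ in $L^2(Q_T)^3$.
\end{description}
\end{prop}

\begin{proof}
\textbf{ad (i)} Use (W.1), the inclusion $B(t)\subseteq K_J+B_{3\ell_k}$ and \eqref{eq:geometry}.

\textbf{ad (ii)} There are finitely many passes, and only their amplitudes depend on $z$. These are continuous
functions of $z\in L^2(I,H)$. A pass depends continuously in $L^2(I,V_2)$ on its amplitude $g\in[0,1]$, by the
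continuity of dilations, \eqref{eq:scaling} and dominated convergence. The time derivatives are bounded in
$L^2(Q_T)^3$, and so they converge weakly.
\end{proof}

\section{The approximate problem}\label{sec:6}

Let again $d\in\{2,3\}$. If $d=2$, no feedback is needed, and we set $U:=\emptyset$, $w_k[z]:=0$ and $G_k:=0$. We fix
$s:=\max\{p^+,10^4\}$. For integers $1\le k_0\le n$ and $z\in\mathcal X=L^s(I,V_s)$ we write
\[
v=v[z]:=\sum_{k=k_0}^nw_k[z],\qquad u:=z+v,\qquad\eps_0:=\sum_{k\ge k_0}8^ke_k^{1/4}.
\]
Note that $\eps_0\to0$ as $k_0\to\infty$. Proposition~\ref{prop:feedback}\,(i) and Lemma~\ref{lem:size} give, with an
absolute constant $C$,
\begin{equation}\label{eq:vsmall}
\|v(t)\|_2+\|\nabla v(t)\|_{p_1}\le C\sum_{k\ge k_0,\;2^{-k-1}\le t}e_k^{1/4}\le C\eps_0t
\qquad\text{for all }t\in\overline I .
\end{equation}
We add the artificial stress $\Sigma_n(z):=\Sigma_n'(z)+\Sigma_n''(z)$, where
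\[
\Sigma_n'(z):=e_{n+1}^{1/2}\frac{|Dz|^{s-2}Dz}{(1+\|Dz\|_s)^{s-1}},\qquad
\Sigma_n''(z):=\lambda_{n+1}^{-s}|Dz|^{s-2}Dz .
\]
The first part stands in for the missing levels $k>n$. The second part makes the problem coercive in $\mathcal X$.

\begin{prop}\label{prop:approx}
For all $1\le k_0\le n$ there is $z\in\mathcal X\cap C^0(\overline I,H)$ with $z(0)=u_0$, such that $u=z+v[z]$
satisfies for all $\varphi\in\mathcal V$ and $t\in\overline I$
\begin{equation}\label{eq:approx}
(u(t),\varphi)+\int_0^t(S(Du)+\Sigma_n(z)-u\otimes u-F,D\varphi)\,dt'=(u_0,\varphi)+\int_0^t(f,\varphi)\,dt'
\end{equation}
and
\begin{equation}\label{eq:zenergy}
\frac12\|z(t)\|_2^2+\int_0^t(S(Du)-F,Dz)+\lambda_{n+1}^{-s}\|Dz\|_s^s\,dt'+W(t)
=\frac12\|u_0\|_2^2+\int_0^t(f,z)\,dt',
\end{equation}
where
\[
W(t):=\int_0^t(\partial_tv,z)-(u\otimes u,Dz)+(\Sigma_n'(z),Dz)\,dt' .
\]
\end{prop}

\begin{proof}
We apply Theorem~\ref{thm:abstract} to $\mathcal Az:=\mathcal M(v[z],z)+\mathcal Bz$, where
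\begin{align*}
\langle\mathcal M(v,z),\varphi\rangle&:=\int_I(S(Dz+Dv)+\Sigma_n(z),D\varphi)\,dt,\\
\langle\mathcal Bz,\varphi\rangle&:=\int_I(\partial_tv[z]-f,\varphi)-(u\otimes u+F,D\varphi)\,dt .
\end{align*}
Since $v(0)=0$, this yields \eqref{eq:approx} and \eqref{eq:zenergy}. In this proof, constants may depend on $n$.

\textbf{1. Boundedness:} By Lemma~\ref{lem:size}, $v$ is bounded in $L^\infty(Q_T)$, and $\nabla v$ and $\partial_tv$
are bounded in $L^2(Q_T)$, uniformly in $z$. As $p\le2$ on the support of $v$, also $Dv$ is bounded in
$L^{p(\cdot,\cdot)}(Q_T)$. Because of $s\ge\max\{p^+,4\}$, the operator $\mathcal A$ is well-defined and bounded.
Moreover, $\mathcal M(v,\cdot)$ is continuous and monotone. Indeed, $S$ is monotone, and $\Sigma_n$ is the derivative
of a convex non-decreasing function of $\|Dz\|_s$, namely of the primitive of
$x\mapsto e_{n+1}^{1/2}(\frac x{1+x})^{s-1}+\lambda_{n+1}^{-s}x^{s-1}$.

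\textbf{2. Bochner coercivity:} By (S.4), $(S(Du),Dz)\ge(S(Dv),Dz)$. Since $(z\otimes z,Dz)=0$, we have
$|(u\otimes u,Dz)|=|(v\otimes v+2v\otimes z,Dz)|\le C(1+\|Dz\|_s^2)$. Therefore,
\[
\langle\mathcal Az,z\mathbf 1_{[0,t]}\rangle\ge\lambda_{n+1}^{-s}\|Dz\|_{L^s(Q_t)}^s
-C\big(1+\|Dz\|_{L^s(Q_t)}^2\big),
\]
and the claim follows from $s>2$.

\textbf{3. Bochner condition (M):} Let $(z^i)$, $z$ and $z^*$ be as in the definition, and $v^i:=v[z^i]$. By
Proposition~\ref{prop:LM}, $z^i\to z$ in $L^s(Q_T)^d$. By Proposition~\ref{prop:feedback}, we get
$z^i+v^i\to u$ in $L^4(Q_T)^d$, $\partial_tv^i\weakto\partial_tv$ in $L^2(Q_T)^d$ and $Dv^i\to Dv$ in
$L^{p(\cdot,\cdot)}(Q_T,\Msym)$. Hence, $\mathcal Bz^i\weakto\mathcal Bz$,
$\langle\mathcal Bz^i,z^i\rangle\to\langle\mathcal Bz,z\rangle$, and $\mathcal M(v^i,\varphi)\to\mathcal M(v,\varphi)$
in $\mathcal X^*$ for each $\varphi\in\mathcal X$. It follows that
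\[
0\le\limsup_{i\to\infty}\langle\mathcal M(v^i,z^i)-\mathcal M(v^i,\varphi),z^i-\varphi\rangle
\le\langle z^*-\mathcal Bz-\mathcal M(v,\varphi),z-\varphi\rangle .
\]
Minty's trick gives $z^*-\mathcal Bz=\mathcal M(v,z)$.
\end{proof}

\section{A priori estimates}\label{sec:7}

Throughout this section, $z$ is a solution from Proposition~\ref{prop:approx}, $w_k:=w_k[z]$, and
\[
\mathcal E(t):=\max_{[0,t]}\|z\|_2^2+\int_{Q_t}|Du|^p+\lambda_{n+1}^{-s}|Dz|^s\,dx\,dt' .
\]
By the data we mean $\Omega$, $T$, $p$, $\alpha$, $\beta_0$, $\beta_1$, $u_0$, $f$ and $F$. The sum in
\eqref{eq:apriori} below is the information that goes beyond the energy estimate.

\begin{prop}\label{prop:apriori}
There is $E>0$, depending only on the data, with the following property. For every $\eta\in(0,1]$ there is
$k_0\in\N$, such that for all $n\ge k_0$ the function $u=z+v[z]$ satisfies \eqref{eq:energy} for all
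$t\in\overline I$, and
\begin{equation}\label{eq:apriori}
\mathcal E(T)+\sum_{k\ge k_0}e_k\int_IG_k\,dt\le E .
\end{equation}
\end{prop}

Proposition~\ref{prop:apriori} will follow from the coercivity of $W$.

\begin{lem}\label{lem:work}
For every $E>0$ there are $C>0$ and $k_*\in\N$, depending only on $E$ and the data, such that for
$k_*\le k_0\le n$ and every $t_*\in\overline I$ with $\mathcal E(t_*)\le2E$
\[
W(t_*)\ge\frac1{20}\sum_{k\ge k_0}e_k\int_0^{t_*}G_k\,dt-C\eps_0t_* .
\]
\end{lem}

For $d=2$ this is trivial, since then $W\ge0$. So let $d=3$ and $\mathcal E(t_*)\le2E$. In the following three
lemmas, $k_0\le k\le n$, and $C$ depends only on $E$ and the data. The first lemma describes the regularity of $z$ in
space and in time.

\begin{lem}\label{lem:modulus}
The following statements hold true:
\begin{description}
\item[(i)] For a.e.\ $t\le t_*$, every $l\ge1$ and all $x\in K_l(t)$ we have
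$|z(t,x)-z_l(t,x)|\le C\sum_{j\ge l}\ell_j(1+G_{j+1}(t))$.
\item[(ii)] Let $t'\le t''\le t_*$, $0<a<a'$, $[t',t'']\times B_{a'}(x)\subseteq U$ and
$h\ge\max\{t''-t',\lambda_{n+1}^{-1}\}$. Then, for $j\in\{0,1\}$,
\[
\big|\nabla^j\big((\omega_a-\omega_{a'})*(z(t'')-z(t'))\big)(x)\big|
\le Ca^{-j}\big(ha^{-4}+h^{1/2}a^{-5/2}\big).
\]
\end{description}
\end{lem}

\begin{proof}
\textbf{ad (i)} For a.e.\ $t$ the function $z(t)$ is continuous, so that $z_j(t)\to z(t)$ pointwise. For $j\ge l$ we write
\[
z_{j+1}-z_j=(z_{j+1}-\omega_{\ell_j}*z_{j+1})+(\omega_{\ell_{j+1}}*z_j-z_j).
\]
Since $B_{\ell_j}(x)\subseteq K_{j+1}(t)$, Lemma~\ref{lem:radial} bounds the first bracket at $x$ by
$4\ell_jG_{j+1}(t)$. The second one is at most
$\ell_{j+1}\|\nabla z_j\|_\infty\le C\ell_{j+1}\ell_j^{-5/2}\le C\ell_j$.

\textbf{ad (ii)} Let $\varphi\in\mathcal V$ with $[t',t'']\times\supp\varphi\subseteq U$. We use \eqref{eq:approx} and
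$z=u-v$. On $(0,t_*)$ we have $\|u\otimes u\|_1+\|\Sigma_n'(z)\|_1\le C$, and
$|(\partial_tv,\varphi)|\le C\|D\varphi\|_\infty$ by Proposition~\ref{prop:pass}\,(ii). Furthermore,
$\|\Sigma_n''(z)\|_{L^1(Q_{t_*})}\le C\lambda_{n+1}^{-1}$. Since $p'\ge2$ in $U$, the functions $S(Du)$, $F$ and $f$ are
bounded by $C$ in $L^2(U\cap Q_{t_*})$. Altogether,
\[
|(z(t'')-z(t'),\varphi)|\le C\big(h\|D\varphi\|_\infty+h^{1/2}\|D\varphi\|_2\big).
\]
We apply this to $\varphi:=(\Psi_a-\Psi_{a'})(\cdot-x)$ and to its first derivatives. This field is smooth,
solenoidal and supported in $B_{a'}(x)$. It satisfies
$(z,\varphi)=\xi\cdot((\omega_a-\omega_{a'})*z)(x)$ and $\|\nabla^{j+1}\varphi\|_q\le Ca^{3/q-4-j}$.
\end{proof}

Let $v_{<k}:=\sum_{k_0\le j<k}w_j$. As $(z\otimes z,Dz)=0$, we have
\begin{equation}\label{eq:Wsplit}
W(t_*)=\int_0^{t_*}\sum_{k=k_0}^nW_k+(\Sigma_n'(z),Dz)\,dt,
\end{equation}
where
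\[
W_k:=(\partial_tw_k,z)-(w_k\otimes w_k+2w_k\otimes v_{<k}+2w_k\otimes z,Dz).
\]
If $w_k(t)\ne0$, let $m$, $X$, $\xi$ and $B$ belong to the pass that is running at time $t$, and set
$\Gamma_k(t):=mc_k\,\kappa(t,X,\xi)$. Otherwise, set $\Gamma_k(t):=0$. We show that $\Gamma_k$ is the main part of $W_k$.

\begin{lem}\label{lem:error}
For a.e.\ $t\le t_*$ it holds
\[
|W_k-\Gamma_k|\le Ce_k+Ce_k^{1/4}e_{k+1}G_{k+1}+C\lambda_k^{350}\sum_{j>k}\ell_j(1+G_{j+1}).
\]
\end{lem}

\begin{proof}
We may assume that $w:=w_k(t)\ne0$. Let $J$ be the slot containing $t$. For solenoidal $\varphi\in W^{1,s}(\R^3)^3$,
integration by parts gives
\begin{equation}\label{eq:ibp}
-2(w\otimes\varphi,D\varphi)=(\varphi\otimes\varphi,\nabla w).
\end{equation}
Hence, $W_k-\Gamma_k=\mathcal N(z)$, where
\[
\mathcal N(\varphi):=\mathcal R(\varphi)-2(w\otimes v_{<k},D\varphi)+(\varphi\otimes\varphi,\nabla w).
\]

\textbf{Step 1: Mollification.} Let $\overline z:=z_{k+1}$. The middle term of $\mathcal N(\varphi)$ equals
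$((v_{<k}\cdot\nabla)w+(w\cdot\nabla)v_{<k},\varphi)$. So Proposition~\ref{prop:pass}\,(i), Lemma~\ref{lem:size} and
$\|z\|_2+\|\overline z\|_2\le C$ yield
\[
|\mathcal N(z)-\mathcal N(\overline z)|\le C\lambda_k^{350}\|z-\overline z\|_{L^\infty(B)}
\le C\lambda_k^{350}\sum_{j>k}\ell_j(1+G_{j+1}).
\]
In the last step we used Lemma~\ref{lem:modulus}\,(i) and $B\subseteq K_{k+1}(t)$.

\textbf{Step 2: The linear terms.} By Proposition~\ref{prop:pass}\,(ii),
$|\mathcal R(\overline z)|\le Ce_k(e_{k+1}G_{k+1}+1)$. Moreover, $\|v_{<k}\|_\infty\le C\lambda_k$ and
$\|w\|_1\le Ce_k^{1/4}\lambda_k^{-210}$ give $|(w\otimes v_{<k},D\overline z)|\le Ce_k^{1/4}e_{k+1}G_{k+1}$.

\textbf{Step 3: The quadratic term.} It remains to show
$|(\overline z\otimes\overline z,\nabla w)|\le Ce_k^{1/4}e_{k+1}G_{k+1}$. This could fail if $z$ were concentrated on
the scale of the vortex, and it is here that the switch \eqref{eq:switch} is needed. Let
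\[
a:=r_k/\lambda_k,\qquad a':=r_k\lambda_k,\qquad h:=r_k^{5/2}\lambda_k^{-5},\qquad y:=\omega_a*\overline z(t).
\]
By \eqref{eq:geometry}, $J\times(B+B_{a'+\ell_{k+1}})\subseteq K_{k+1}$. Therefore, $|Dy|\le G_{k+1}$ in $B$, and
Lemma~\ref{lem:radial} gives $|\overline z-y|\le4aG_{k+1}$ in $B$. Using \eqref{eq:ibp} for $y$ and
Lemma~\ref{lem:size}, we get
\begin{align*}
|(\overline z\otimes\overline z,\nabla w)|
&\le CaG_{k+1}\|\nabla w\|_2+2\|w\|_1\|y\|_{L^\infty(B)}G_{k+1}\\
&\le Ce_k^{1/4}\big(\lambda_k^{-1}+r_k^{3/2}\|y\|_{L^\infty(B)}\big)G_{k+1}.
\end{align*}
Since $\lambda_k^{-1}=e_{k+1}$, it suffices to prove
\begin{equation}\label{eq:noconc}
\|y\|_{L^\infty(B)}\le C\lambda_k^{-1}r_k^{-3/2}.
\end{equation}
Fix $x\in B$ and put $Y(t'):=((\omega_a-\omega_{a'})*\overline z(t'))(x)$. Then,
\[
|y(x)-Y(t)|=|(\omega_{a'}*\overline z(t))(x)|\le C(a')^{-3/2}\le C\lambda_k^{-1}r_k^{-3/2}.
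\]
By Lemma~\ref{lem:radial}, $|Y(t')|\le4a'G_{k+1}(t')$ for $t'\in J$. From $w\ne0$ we infer $\zeta_J>0$, i.e.,
$\int_JG_{k+1}\,dt'\le2\lambda_k^{-7}$. We have $\lambda_{n+1}^{-1}\le\lambda_k^{-400}\le h\le\tau_k/N_k$, so that
$[t-h,t]\subseteq J$ by (W.3). Now we compare $Y(t)$ with its mean value over $[t-h,t]$. Lemma~\ref{lem:modulus}\,(ii),
averaged with $\omega_{\ell_{k+1}}$, gives
\[
|Y(t)|\le\frac{8a'\lambda_k^{-7}}h+C\big(ha^{-4}+h^{1/2}a^{-5/2}\big)
\le C\big(\lambda_k^{-1}r_k^{-3/2}+r_k^{-5/4}\big).
\]
As $r_k^{1/4}\le\lambda_k^{-1}$, this proves \eqref{eq:noconc}.
\end{proof}

\begin{lem}\label{lem:gain}
It holds
\[
\int_0^{t_*}\Gamma_k\,dt\ge\int_0^{t_*}\frac{e_k}{10}G_k-Ce_ke_{k+1}G_{k+1}-C8^ke_k\,dt .
\]
\end{lem}

\begin{proof}
Outside of the slots of level $k$ we have $\Gamma_k=G_k=0$. If $t_*$ lies in the interior of a slot $J$, then
$t_*\ge2^{-k-1}$, and the bounds for $\kappa$ and $G_k$ from Section~\ref{sec:5} give
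\[
\int_{J\cap(0,t_*)}|\Gamma_k|+e_kG_k\,dt\le Ce_k\tau_k\lambda_k^{20}\le C2^ke_kt_* .
\]
Thus, it suffices to prove the inequality with $(0,t_*)$ replaced by a slot $J\subseteq[0,t_*]$.

\textbf{Step 1: The compression varies little in $J$.} Let $x\in K_J+B_{2\ell_k}$. We use
Lemma~\ref{lem:modulus}\,(ii) with $j=1$, $a=R_k$, $a'=2^{-k-3}$ and $h=\tau_k$, which is allowed by
\eqref{eq:geometry}. Since $\tau_kR_k^{-5}+\tau_k^{1/2}R_k^{-7/2}\le2$ and
$\|\nabla(\omega_{a'}*z)\|_\infty\le C8^k$, we obtain
\begin{equation}\label{eq:osc}
|\kappa(t,x,\xi)-\kappa(t',x,\xi)|\le C8^k\qquad\text{for all }t,t'\in J,\ \xi\in\mathbb S^2 .
\end{equation}
Consequently, the pass with the indices $i,j$ contributes to $\int_J\Gamma_k\,dt$ at least
\[
e_k\,\zeta_J^3\gamma_{ij}^3\,\frac{\tau_k}{N_k}\,(\kappa_j-C8^k).
\]
By (W.1), (W.2), $|\kappa_j|\le C\lambda_k^{20}$ and $M/N_k\le C\lambda_k^{-20}$, we have
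$N_k^{-1}\sum_{i,j}\gamma_{ij}^3\kappa_j\ge\kappa^*-C$. Hence,
\begin{equation}\label{eq:gain1}
\int_J\Gamma_k\,dt\ge e_k\tau_k\big(\zeta_J^3\kappa^*-C8^k\big).
\end{equation}

\textbf{Step 2: A lower bound for $\kappa^*$.} Let $t\in J$ and $x_0\in K_J$. The matrix $A:=Dz_k(t,x_0)$ is
symmetric and trace-free, so its smallest eigenvalue is at most $-|A|/\sqrt6$. Let $\xi$ be a corresponding unit
eigenvector. Since $(L_k+R_k)\|\nabla^2z_k\|_\infty\le CL_k\ell_k^{-7/2}=C$, we get
\[
\big(\omega_{\ell_k}*\overline\kappa(t,\cdot,\xi)\big)(x_0)
=-\int_0^1b(\vartheta)^3\,\xi\otimes\xi:(\omega_{R_k}*Dz_k(t))(x_0+\vartheta L_k\xi)\,d\vartheta
\ge\frac{|A|}{4\sqrt6}-C .
\]
Thus, $\overline\kappa(t,x,\xi)\ge\frac1{10}|A|-C$ at some $x\in B_{\ell_k}(x_0)$. By the Lipschitz bound for
$\overline\kappa$, the same holds at one of the points $(x_j,\xi_j)$, with a larger $C$. Together with \eqref{eq:osc}
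this gives $\kappa^*\ge\frac1{10}|A|-C8^k$. As $K_J\ne\emptyset$ and $K_k(t)\subseteq K_J$, we conclude
$\kappa^*\ge\frac1{10}G_k(t)-C8^k$ for all $t\in J$. So \eqref{eq:gain1} turns into
\[
\int_J\Gamma_k\,dt\ge\zeta_J^3\,\frac{e_k}{10}\int_JG_k\,dt-C8^ke_k\tau_k .
\]

\textbf{Step 3: The loss due to the switch.} If $\zeta_J<1$, then $\lambda_k^7\int_JG_{k+1}\,dt>1$. Using
\eqref{eq:Gcrude}, we find in any case
\[
(1-\zeta_J^3)\,e_k\int_JG_k\,dt\le Ce_k\tau_k\lambda_k^{12}\int_JG_{k+1}\,dt\le Ce_ke_{k+1}\int_JG_{k+1}\,dt .
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:work})]
By H\"older's inequality and $s\ge10^4$, we have
$G_j\le C\ell_j^{-3/s}\|Dz\|_s\le Ce_j^{-1/4}\|Dz\|_s$. In particular,
$\mathcal G:=\sum_{j\ge k_0}e_j\int_0^{t_*}G_j\,dt$ is finite. Bernoulli's inequality gives
$x^s(1+x)^{1-s}\ge x-s$ for $x\ge0$. Hence, if $k_*$ is large,
\[
\sum_{j>n}e_jG_j\le Ce_{n+1}^{3/4}\|Dz\|_s\le e_{n+1}^{1/2}\|Dz\|_s\le(\Sigma_n'(z),Dz)+s\,e_{n+1}^{1/2}.
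\]
We insert this, Lemma~\ref{lem:error} and Lemma~\ref{lem:gain} into \eqref{eq:Wsplit}. For $j>k_0$ we have
\[
\ell_j\sum_{k_0\le k<j}\lambda_k^{350}\le2\lambda_{j-1}^{350}\lambda_j^{-2}=2\lambda_{j-1}^{-50}e_{j+1}\le e_je_{j+1}.
\]
Therefore,
\[
W(t_*)\ge\frac{\mathcal G}{10}-C\sum_{j\ge k_0}e_j^{1/4}e_{j+1}\int_0^{t_*}G_{j+1}\,dt-C\eps_0t_*
\ge\Big(\frac1{10}-Ce_{k_0}^{1/4}\Big)\mathcal G-C\eps_0t_* .
\]
It remains to choose $k_*$ so large that $Ce_{k_*}^{1/4}\le\frac1{20}$.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop:apriori})]
For $\eta\in(0,1]$ consider the inequality
\begin{equation}\label{eq:boot}
\begin{split}
\frac12\|z(t)\|_2^2&+\int_0^t(S(Du)-F,Du)+\lambda_{n+1}^{-s}\|Dz\|_s^s+\frac1{20}\sum_{k\ge k_0}e_kG_k\,dt'\\
&\le\frac12\|u_0\|_2^2+\int_0^t(f,z)\,dt'+\frac\eta2t .
\end{split}
\end{equation}
By (S.3) and the inequalities of Young and Gr\"onwall, there is $E>\|u_0\|_2^2$, depending only on the data, such that
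the validity of \eqref{eq:boot} for all $t\le t_*$ implies
\begin{equation}\label{eq:boot2}
\mathcal E(t_*)+\sum_{k\ge k_0}e_k\int_0^{t_*}G_k\,dt\le E .
\end{equation}
Let $k_*$ be given by Lemma~\ref{lem:work} for this $E$, and let $k_*\le k_0\le n$. The function $\mathcal E$ is
continuous and non-decreasing with $\mathcal E(0)<E$. Let $t_*\in(0,T]$ be maximal with $\mathcal E(t_*)\le2E$. Since
$p'\ge p_1'$ in $U$, we have $\|S(Du)-F\|_{L^{p_1'}(U\cap Q_{t_*})}\le C$. So \eqref{eq:vsmall} yields for $t\le t_*$
\begin{equation}\label{eq:cross}
\Big|\int_0^t(S(Du)-F,Dv)\,dt'\Big|+\Big|\int_0^t(f,v)\,dt'\Big|
+\big|\|u(t)\|_2^2-\|z(t)\|_2^2\big|\le C\eps_0t .
\end{equation}
We combine \eqref{eq:zenergy} with \eqref{eq:cross} and with Lemma~\ref{lem:work}, applied at the time $t$. If $k_0$ is so
large that $C\eps_0\le\frac\eta4$ for the constants in these two estimates, we obtain \eqref{eq:boot} for all
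$t\le t_*$. Thus, \eqref{eq:boot2} holds, and the maximality of $t_*$ forces $t_*=T$. This proves \eqref{eq:apriori}.
Finally, \eqref{eq:energy} follows from \eqref{eq:boot} and \eqref{eq:cross}.
\end{proof}

\section{Existence theorem}\label{sec:8}

Recall that for $d=3$ the set $U$ is the largest open subset of $Q_T$ on which $p\le\frac65+10^{-6}$ almost
everywhere, and that $U=\emptyset$ for $d=2$. Let $U'$ be the set of all points of $Q_T$ which have a neighbourhood on
which $\essinf p>\frac{2d}{d+2}$. Our only assumption on the regularity of the exponent is:
\begin{description}
\item[(P)] $\{t\}\times\Omega\subseteq U\cup U'$ for a.e.\ $t\in I$.
\end{description}
Every point of continuity of $p$ belongs to $U\cup U'$. Hence, (P) holds for all continuous exponents, and the
following theorem contains Theorem~\ref{thm:intro}. Condition (P) also holds if $p$ is continuous except at a null set of
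times, and for every measurable $p$ with $p^->\frac{2d}{d+2}$ or $p^+\le p_1$.

\begin{thm}[Main theorem]\label{thm:main}
Let $\Omega\subseteq\R^d$, $d\in\{2,3\}$, be a bounded domain and $T<\infty$. Let $p$ be measurable with
$1<p^-\le p^+<\infty$ and (P), and let $S$ satisfy (S.1)--(S.4). Then, for all data as in \eqref{eq:data} and every
$\eta>0$, there is a weak solution $u$ of \eqref{eq:model} which satisfies \eqref{eq:energy} for every
$t\in\overline I$. In particular, $u(t)\to u_0$ strongly in $H$ as $t\to0$.
\end{thm}

\begin{proof}
We may assume $\eta\le1$. Let $k_0$ be given by Proposition~\ref{prop:apriori}. For $n\ge k_0$, let $z^n$ be a solution
from Proposition~\ref{prop:approx}, and let $v^n$, $u^n=z^n+v^n$ and $G_k^n$ be the corresponding quantities.

\textbf{1. Convergence of the approximate solutions:} By \eqref{eq:apriori}, \eqref{eq:vsmall} and Korn's inequality,
$(u^n)$ is bounded in $C^0(\overline I,H)\cap L^{p^-}(I,V_{p^-})$, $(Du^n)$ in $L^{p(\cdot,\cdot)}(Q_T)$ and
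$(S(Du^n))$ in $L^{p'(\cdot,\cdot)}(Q_T)$. Moreover,
\[
\|\Sigma_n(z^n)\|_{L^{s'}(Q_T)}\le C\big(e_{n+1}^{1/2}+\lambda_{n+1}^{-1}\big)\to0 .
\]
By \eqref{eq:approx}, the functions $t\mapsto(u^n(t),\varphi)$ are equi-continuous for each $\varphi\in\mathcal V$. So
there are $u\in C_w(\overline I,H)\cap L^{p^-}(I,V_{p^-})$ and $\overline S$, such that for a subsequence
\begin{equation}\label{eq:conv}
\begin{alignedat}{4}
u^n(t)&\weakto u(t)&&\quad\text{in }H\text{ for all }t\in\overline I,\qquad&
u^n&\weakto u&&\quad\text{in }L^{p^-}(I,V_{p^-}),\\
Du^n&\weakto Du&&\quad\text{in }L^{p(\cdot,\cdot)}(Q_T,\Msym),\qquad&
S(Du^n)&\weakto\overline S&&\quad\text{in }L^{p'(\cdot,\cdot)}(Q_T,\Msym).
\end{alignedat}
\end{equation}
By Proposition~\ref{prop:LM}, $u^n\to u$ in $L^{p^-}(Q_T)^d$. We may also assume that $(Du^n)$ generates a Young measure
$(\nu_y)_{y\in Q_T}$. Then, for a.e.\ $y\in Q_T$,
\begin{equation}\label{eq:moments}
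\langle\nu_y,A\rangle=Du(y),\qquad\langle\nu_y,S(y,A)\rangle=\overline S(y),\qquad
\langle\nu_y,|A|^{p(y)}+|S(y,A)|^{p'(y)}\rangle<\infty,
\end{equation}
where the last property follows from \eqref{eq:lsc}.

\textbf{2. Absence of concentrations:} We claim that every point of $U\cup U'$ has a neighbourhood on which $(u^n)$ is
bounded in $L^q$ for some $q>2$.

Around a point of $U'$ we choose a cylinder $I'\times\Omega'$, with a ball $\Omega'$, on which $p\ge p_0$ for some
$p_0\in(\frac{2d}{d+2},2)$. By Korn's second inequality, $(u^n)$ is bounded in $L^{p_0}(I',W^{1,p_0}(\Omega')^d)$.
Parabolic interpolation with the bound in $L^\infty(I,H)$ gives the claim with $q=p_0\frac{d+2}d$.

A point of $U$ lies in the interior of $K_l$ for some $l\ge k_0$. Lemma~\ref{lem:modulus}\,(i), the inequality
$\ell_j\le e_{j+1}$ and \eqref{eq:apriori} yield
\[
\int_I\|z^n(t)\|_{L^\infty(K_l(t))}\,dt\le C\ell_l^{-3/2}+C\sum_{j\ge l}e_{j+1}\int_I1+G_{j+1}^n\,dt\le C(l).
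\]
Hence, $(z^n)$ is bounded in $L^3(K_l)^3$. By \eqref{eq:vsmall} and Sobolev's inequality, $(v^n)$ is bounded in
$L^\infty(I,L^q(\Omega)^3)$ with $q=\frac{3p_1}{3-p_1}\in(2,3)$. This proves the claim.

Consequently, every point of $U\cup U'$ has a neighbourhood on which
\begin{equation}\label{eq:convective}
u^n\otimes u^n\to u\otimes u\quad\text{in }L^\sigma\text{ for some }\sigma>1 .
\end{equation}
Let $K\subseteq\Omega$ be compact. The set of all $t\in I$ with $\{t\}\times K\subseteq U\cup U'$ is open, and it has
full measure by (P). Exhausting it by compact sets and using the bound in $L^\infty(I,H)$, we see that
$u^n\otimes u^n\to u\otimes u$ in $L^1(I\times K)$. So we can pass to the limit in \eqref{eq:approx}, and we obtain
\eqref{eq:weak} with $\overline S$ in place of $S(Du)$.

\textbf{3. Identification of $\overline S$ and $S(Du)$:} Let $Q=(t_0,t_1)\times\Omega'$, with a ball $\Omega'$, be a
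cylinder on which \eqref{eq:convective} holds with $1<\sigma\le\min\{p^-,s'\}$. Countably many such cylinders cover
$Q_T$ up to a null set. We use a local pressure decomposition as in \cite{Wo07}. Let
\begin{gather*}
B_n:=S(Du^n)-\overline S+\Sigma_n(z^n)-u^n\otimes u^n+u\otimes u,\qquad
\pi_n:=\Delta^{-1}\dv\dv(\mathbf 1_QB_n),\\
h_n(t):=(u^n-u)(t)-(u^n-u)(t_0)-\int_{t_0}^t\dv(B_n-\pi_n\Id)\,dt' ,
\end{gather*}
where $\Delta^{-1}$ is taken on $\R^d$. Then, $B_n\weakto0$ in $L^\sigma(Q)$, and by the Calder\'on--Zygmund inequality
also $\pi_n\weakto0$ in $L^\sigma(Q)$. The distributions $h_n(t)$, $t\in(t_0,t_1)$, are uniformly bounded in
$W^{-1,\sigma}(\Omega')^d$, and by \eqref{eq:conv} they tend to zero for each $t$. They are solenoidal by the choice of
$\pi_n$. By \eqref{eq:approx} and its limit, they vanish on solenoidal test fields in $\Omega'$, i.e., they are
gradients. Therefore, $h_n(t)$ is harmonic in $\Omega'$. Interior estimates and dominated convergence give $Dh_n\to0$
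in $L^\sigma(Q')$ for every $Q'=(t_0,t_1)\times\Omega''$ with $\Omega''\subset\subset\Omega'$.

Thus, $A_n:=D(u^n-u-h_n)$ tends weakly to zero in $L^\sigma(Q')$. The first equation in \eqref{eq:constraints} holds
because $u^n-u-h_n$ is solenoidal, and the second one holds by the definition of $h_n$. The pair $(A_n,B_n)$ differs from
$(Du^n-Du,S(Du^n)-\overline S)$ by a sequence that tends to zero in measure. Hence, its Young measure at $y$ is the image of
$\nu_y$ under $A\mapsto(A-Du(y),S(y,A)-\overline S(y))$. In view of \eqref{eq:moments}, Proposition~\ref{prop:cc} applies
with $q(y)=p(y)$. We obtain
\begin{equation}\label{eq:divcurl}
\langle\nu_y,S(y,A):A\rangle=\overline S(y):Du(y)\qquad\text{for a.e.\ }y\in Q_T .
\end{equation}
For such $y$ and all $B\in\Msym$, condition (S.4) gives
\[
0\le\langle\nu_y,(S(y,A)-S(y,B)):(A-B)\rangle=(\overline S(y)-S(y,B)):(Du(y)-B).
\]
Since $S(y,\cdot)$ is continuous, Minty's trick yields $\overline S(y)=S(y,Du(y))$. So $u$ is a weak solution.

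\textbf{4. Energy inequality:} By (S.3), \eqref{eq:lsc} and \eqref{eq:divcurl}, for every $t\in\overline I$
\[
\int_0^t(S(Du),Du)\,dt'\le\liminf_{n\to\infty}\int_0^t(S(Du^n),Du^n)\,dt' .
\]
Each $u^n$ satisfies \eqref{eq:energy} by Proposition~\ref{prop:apriori}. Due to \eqref{eq:conv}, so does $u$. In
particular, $\limsup_{t\to0}\|u(t)\|_2\le\|u_0\|_2$, which together with the weak continuity of $u$ gives
$u(t)\to u_0$ in $H$.
\end{proof}

\section{Application}\label{sec:9}

We return to electrorheological fluids. Let $\mathbf E:Q_T\to\R^d$ be a bounded electric field which is continuous except
at finitely many switching times. Let $\tilde p:[0,\infty)\to(1,\infty)$ be an arbitrary continuous material function, and
\begin{equation}\label{eq:ER}
p:=\tilde p(|\mathbf E|^2),\qquad S(t,x,A):=\mu(\delta+|A|)^{p(t,x)-2}A,\qquad\mu>0,\ \delta\ge0 .
\end{equation}
Then, (P) and (S.1)--(S.4) are satisfied. In the absence of forces, the error in the energy inequality can be absorbed into
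an arbitrarily small fraction of the dissipation. In particular, the kinetic energy never exceeds its initial value.

\begin{cor}
Let $p$ and $S$ be given by \eqref{eq:ER}. Then, \eqref{eq:model} has a weak solution for all data as in \eqref{eq:data}.
If $f=0$ and $F=0$, then for every $\theta\in(0,1)$ there is a weak solution with
\[
\frac12\|u(t)\|_2^2+\theta\int_0^t(S(Du),Du)\,dt'\le\frac12\|u_0\|_2^2\qquad\text{for all }t\in\overline I .
\]
\end{cor}

\begin{proof}
The first assertion is Theorem~\ref{thm:main}. In the second one we take $u=0$ if $u_0=0$. Otherwise, we choose
$\varphi\in\mathcal V$ with $(u_0,\varphi)=2$. All weak solutions that satisfy \eqref{eq:energy} with some $\eta\le1$ obey
common bounds for $u$ in $L^\infty(I,H)$ and for $S(Du)$ in $L^{p'(\cdot,\cdot)}(Q_T)$. So \eqref{eq:weak} provides
$t_0\in(0,T]$, independent of the solution, with $(u(t),\varphi)\ge1$ for $t\le t_0$. Since
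$(u,\varphi)=-2(Du,D\Delta^{-1}\varphi)$, there is $c>0$ with $\|Du(t)\|_1\ge c$ for a.e.\ $t\le t_0$. For every $\eps>0$
we have $|A|\le\eps+C_\eps S(t,x,A):A$. Hence, $(S(Du),Du)\ge c'>0$ for a.e.\ $t\le t_0$, with $c'$ independent of the
solution. As the dissipation is non-negative, it follows that $\int_0^t(S(Du),Du)\,dt'\ge c't_0t/T$ for all
$t\in\overline I$. Now apply Theorem~\ref{thm:main} with $\eta:=\min\{1,(1-\theta)c't_0/T\}$.
\end{proof}

\begin{rmk}
Three questions are not settled by our method. First, we do not obtain \eqref{eq:energy} with $\eta=0$, because the bound
in step~2 of the proof of Theorem~\ref{thm:main} degenerates as $k_0\to\infty$. Second, (P) excludes exponents that jump
in space from a value at most $\frac65$ to a value above $p_1$. Third, the restriction $d\le3$ stems from
Lemma~\ref{lem:hill}, where an explicit three-dimensional travelling wave is used.
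\end{rmk}

\end{document}
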